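# Khintchine-type theorems on manifolds: an asymptotic formula for all monotone approximating functions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We count the integer solutions of a linear Diophantine inequality at a typical point of a nondegenerate submanifold of $\mathbb R^n$. The resulting formula requires the same smoothness and monotonicity as the convergence theorem of Bernik, Kleinbock and Margulis [BKM]. It contains that theorem, together with the converse conjectured in [BKM, §8.5]. The proof compares the manifold with the ambient space through an equidistribution theorem for lattices, which rests on an incidence estimate.

**Notation.** Points $\mathbf y\in\mathbb R^n$ are rows and $\mathbf q\in\mathbb Z^n$ are columns. The distance from $\xi\in\mathbb R$ to $\mathbb Z$ is $|\langle\xi\rangle|$. The symbols $\|\mathbf q\|$ and $\|\mathbf t\|$ denote supremum norms. Other vectors carry Euclidean or Hermitian norms, and group elements the operator norm. Lebesgue and Haar measures are written $|\cdot|$.

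Outside the term "$(C,\alpha)$-good", $C$ and $\kappa$ denote large and small positive constants that depend only on the dimensions and the order of smoothness. They may change from line to line. Constants implied by $\ll$ may also depend on the manifold.

**Counting solutions in $\mathbb R^n$.** For $\Psi:\mathbb Z^n\smallsetminus\{0\}\to[0,\infty)$, let $\mathcal W(\Psi)$ be the set of $\mathbf y$ for which
$$|\langle\mathbf y\mathbf q\rangle|\le\Psi(\mathbf q)\tag{1.1}$$
has infinitely many solutions. Let $\mathcal N(\mathbf y,Q)$ be the number of solutions with $0<\|\mathbf q\|\le Q$. When $\Psi<1/2$, its mean over $[0,1]^n$ is
$$\Sigma(Q)=\sum_{0<\|\mathbf q\|\le Q}2\Psi(\mathbf q).$$
Call $\Psi$ *monotone* if, for every $i$,
$$\Psi(q_1,\dots,q_i,\dots,q_n)\ge\Psi(q_1,\dots,q_i',\dots,q_n)\quad\text{when }|q_i|\le|q_i'|,\ q_iq_i'>0.$$
For non-increasing $\psi$, examples are the *standard* function $\psi(\|\mathbf q\|^n)$, the *weighted* functions $\psi(\max|q_i|^{1/s_i})$, and the *multiplicative* function $\psi(\Pi_+(\mathbf q))$, where $\Pi_+(\mathbf q)=\prod\max(|q_i|,1)$.

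The asymptotics of $\mathcal N$ at Lebesgue-typical points are due to Schmidt [S1, S2]. We shall use his result for $n=1$ (see also [H, Chapter 4]). If $\psi:\mathbb N\to[0,1/2)$ is non-increasing and $S=\sum_{q\le Q}2\psi(q)$, then for $\varepsilon>0$ and almost all $y$,
$$\#\{1\le q\le Q:|\langle yq\rangle|\le\psi(q)\}=S+O\big(1+S^{1/2}\log^{2+\varepsilon}(2+S)\big).\tag{1.2}$$

**Diophantine approximation on manifolds.** Let $U\subset\mathbb R^d$ be open, $m\in\mathbb N$, and let $\mathbf f=(f_1,\dots,f_n):U\to\mathbb R^n$ be of class $C^m$. For $l\le m$, the map is *$l$-nondegenerate at $x$* if its partial derivatives at $x$ of orders $1,\dots,l$ span $\mathbb R^n$. It is *nondegenerate* if this happens, for some $l$, at almost every $x$.

Kleinbock and Margulis [KM1] proved that for nondegenerate $\mathbf f$ and almost all $x$,
$$\mathbf f(x)\notin\mathcal W(\Pi_+^{-1-\varepsilon})\quad\text{for all }\varepsilon>0.\tag{1.3}$$
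This was sharpened as follows; the standard case was found independently by Beresnevich [Be].

**Theorem A** [BKM, Theorem 1.1]. *If $\mathbf f$ is nondegenerate, $\Psi$ is monotone and $\sum\Psi(\mathbf q)<\infty$, then $\mathbf f(x)\notin\mathcal W(\Psi)$ for almost all $x$.*

It is conjectured in [BKM, §8.5] that divergence of the series gives full measure, for every monotone $\Psi$. This was proved for standard functions in [BBKM] and for weighted ones in [BBV]. For the related simultaneous multiplicative problem, divergence results have been obtained for planar lines [CY], for certain hypersurfaces [CYu], and recently for planar curves [DJ]. Counting theorems for self-similar measures appear in [BHZ, AG].

**Main results and the structure of the paper.**

**Theorem 1.1.** *There is $c=c(n,d,m)\in(0,1/2)$ with the following property. Let $\mathbf f:U\to\mathbb R^n$ be a nondegenerate $C^m$ map, let $\Psi:\mathbb Z^n\smallsetminus\{0\}\to[0,1/2)$ be monotone, and let $\varepsilon>0$. Then for almost all $x\in U$, as $Q\to\infty$,*
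$$\mathcal N(\mathbf f(x),Q)=\Sigma(Q)+O\Big(1+\Sigma(Q)^{1/2}\log^{2+\varepsilon}\big(2+\Sigma(Q)\big)+\sum_{0<\|\mathbf q\|\le Q}\frac{\Psi(\mathbf q)}{\|\mathbf q\|^{c}}\Big).\tag{1.4}$$

If $\Sigma(Q)\ll Q^{2c}$, the last sum is $O(\Sigma(Q)^{1/2})$, and the error is that of (1.2). For larger $\Psi$ this sum cannot in general be omitted (§6.2). Splitting it at $\|\mathbf q\|=\Sigma(Q)^{1/n}$ shows that it is always $O(\Sigma(Q)^{1-c/n})$. Replacing $\Psi$ by $\min(\Psi,1/3)$ where necessary, we obtain the following.

**Corollary 1.2.** *Let $\mathbf f$ be nondegenerate and $\Psi$ monotone. The set $\{x:\mathbf f(x)\in\mathcal W(\Psi)\}$ is null if $\sum\Psi(\mathbf q)$ converges, and has full measure if it diverges. In the latter case, if $\Psi<1/2$, then almost everywhere*
$$\mathcal N(\mathbf f(x),Q)=\Sigma(Q)+O\big(\Sigma(Q)^{1-c/n}\big).$$
*In particular this applies to $\Psi=\psi\circ\Pi_+$ when $\psi$ is non-increasing and $\sum_k(\log k)^{n-1}\psi(k)=\infty$.*

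Let $X$ be the space of unimodular lattices in $\mathbb R^{n+1}$. For $\mathbf t\in\mathbb R^n$ put $t_0=t_1+\dots+t_n$ and
$$a_{\mathbf t}=\operatorname{diag}(2^{t_0},2^{-t_1},\dots,2^{-t_n}),\qquad u(\mathbf y)=\begin{pmatrix}1&\mathbf y\\0&I_n\end{pmatrix},\qquad\Lambda_{\mathbf y}=u(\mathbf y)\mathbb Z^{n+1}.$$
For $\phi:X\to\mathbb R$, let $\|\phi\|_{\rm Lip}$ be the least $M$ such that $|\phi|\le M$ and $|\phi(h\Lambda)-\phi(\Lambda)|\le M\|h-I\|$ for all $h\in SL_{n+1}(\mathbb R)$ and $\Lambda\in X$. On subsets of $\mathbb R^d$, the Lipschitz norm likewise includes the supremum. Theorem 1.1 will be reduced to the following comparison.

**Theorem 1.3.** *Let $n,m\ge2$. Suppose that the $C^m$ map $\mathbf f$ is $l$-nondegenerate at $x_0$, and that $\nabla f_i(x_0)\ne0$ for all $i$. There are a neighborhood $V$ of $x_0$ and $c_1=c_1(n,d,l)>0$ such that, for all $\mathbf t\in[0,\infty)^n$ and all Lipschitz $\psi$ and $\phi$,*
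$$\int_V\psi(x)\phi(a_{\mathbf t}\Lambda_{\mathbf f(x)})\,dx=\int_V\psi\,dx\int_{[0,1]^n}\phi(a_{\mathbf t}\Lambda_{\mathbf y})\,d\mathbf y+O\big(2^{-c_1\|\mathbf t\|}\|\psi\|_{\rm Lip}\|\phi\|_{\rm Lip}\big).$$

The error decays with $\max t_i$, even if other coordinates of $\mathbf t$ stay bounded. This is what allows an arbitrary monotone $\Psi$.

Equidistribution of translates of curves, without a rate, is due to Shah [Sh] (see also [SY]), and we use his device of straightening the tangent direction. Rates were obtained for Lebesgue measure in [KM2], and for planar curves in [Y, DJ]. Our Theorem 4.1 is an effective Ratner-type theorem for a root subgroup. Its closest predecessors are those of Strömbergsson [St] for $SL_2\ltimes\mathbb R^2$ and of L. Yang [Y] for $SL_3$. Its general plan (non-concentration, gain of dimension, spectral gap) is that of [LMW, Y, BHZ], but here the gain comes from an elementary inequality.

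Section 2 contains a nondivergence estimate over number fields. The incidence inequality is proved in §3 and applied to horocycles in §4. In §5 we show that few horocycles tangent to the manifold fail to equidistribute, which gives Theorem 1.3. Section 6 deduces Theorem 1.1 and discusses its error term.

## 2. $(C,\alpha)$-good functions and heights

A continuous function $\varphi$ is *$(C,\alpha)$-good* on a subset of $\mathbb R^d$ if, for every ball $B$ in that subset and every $\varepsilon>0$,
$$|\{x\in B:|\varphi(x)|<\varepsilon\sup\nolimits_B|\varphi|\}|\le C\varepsilon^\alpha|B|.$$
A family is *good* if the constants are uniform. Polynomials of bounded degree on $\mathbb R$ form a good family. So do the linear combinations of $1,f_1,\dots,f_n$ near an $l$-nondegenerate point, with $\alpha=1/(dl)$ [KM1, Propositions 3.2 and 3.4].

The definition shows that the norm of a vector with good coordinates is good. It also shows that a product of boundedly many good functions is good, and that its supremum on a ball is comparable to the product of the suprema.

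**Theorem 2.1** [KM1, Theorem 4.1]. *Let $B\subset\mathbb R^d$ be a ball, and let $s$ range over a poset whose chains have at most $r$ elements. Let $\varphi_s\ge0$ be $(C,\alpha)$-good on $3^rB$, with $\sup_B\varphi_s\ge1$. Suppose that at each point only finitely many $\varphi_s$ are less than $1$. Then for $0<\varepsilon\le1$, every $x\in B$ outside a set of measure $O_{d,r,C}(\varepsilon^\alpha|B|)$ admits a chain such that $\varepsilon\le\varphi_s(x)\le1$ on the chain, and $\varphi_s(x)\ge1$ for every other $s$ comparable with all its elements.*

We need a version for number fields, in the spirit of [KT], that is uniform in the field. Let $\mathbb F\subset\mathbb C$ be a number field. For each embedding $\sigma:\mathbb F\to\mathbb C$, let $h_\sigma:3^rB\to GL_r(\mathbb C)$ be continuous. For $0\ne\omega\in\bigwedge^j\mathbb F^r$, let $\mathfrak a_\omega$ be the fractional ideal generated by its coordinates, and put
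$$\operatorname{ht}_x(\omega)=\operatorname{Nm}(\mathfrak a_\omega)^{-1}\prod_\sigma\|h_\sigma(x)\omega^\sigma\|.$$
This is invariant under $\mathbb F^\times$. Since $\mathfrak a_{\omega\wedge v}\subset\mathfrak a_\omega\mathfrak a_v$, we have $\operatorname{ht}_x(\omega\wedge v)\le\operatorname{ht}_x(\omega)\operatorname{ht}_x(v)$ for $v\in\mathbb F^r$ with $\omega\wedge v\ne0$.

**Lemma 2.2.** *Suppose that for all $j\ge1$ and all nonzero decomposable $\omega\in\bigwedge^j\mathbb F^r$, the function $\operatorname{ht}_x(\omega)$ is $(C,\alpha)$-good on $3^rB$, with supremum over $B$ at least $\rho^j$. Then for $M>0$,*
$$|\{x\in B:\operatorname{ht}_x(v)<M\text{ for some }v\in\mathbb F^r\smallsetminus\{0\}\}|\ll_{d,r,C}(M/\rho)^\alpha|B|.$$

*Proof.* We may assume that $\varepsilon=M/\rho\le1$. Apply Theorem 2.1 to the nonzero subspaces $s\subset\mathbb F^r$, with $\varphi_s=\rho^{-\dim s}\operatorname{ht}_x(\omega_s)$, where $\omega_s$ represents $s$. The finiteness condition is Northcott's theorem. Put $\varphi_{\{0\}}=1$.

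Suppose $x$ admits a chain, and let $v\ne0$. Adjoin $\{0\}$ to the chain, and let $s$ be the largest member not containing $v$. Then $s+\mathbb Fv$ is comparable with every member. Hence $\varepsilon\le\varphi_{s+\mathbb Fv}(x)\le\operatorname{ht}_x(v)/\rho$. ∎

## 3. An incidence estimate

In §§3–5 we assume $n\ge2$ and fix $1\le k\le n$. Coordinates are numbered $0,\dots,n$, the matrix units are $E_{ij}$, and $\mathbb R^{k+1}$ is the span of $e_0,\dots,e_k$. Let
$$H=\left\{\begin{pmatrix}A&*\\0&I_{n-k}\end{pmatrix}:A\in SL_{k+1}(\mathbb R)\right\},\qquad H(K)=\{h\in H:\|h\|\le K\}.$$
This group is connected and unimodular, and $\|h^{-1}\|\le\|h\|^n$. Let $\mathfrak h$ be its Lie algebra, with the Euclidean norm, and let $N=\dim\mathfrak h$. Put
$$v(s)=I+sE_{01},\qquad b_L=\operatorname{diag}(L,L^{-1},1,\dots,1).$$

Call the positions $(0,1)$, $(0,j)$, $(j,1)$, with $j\ge2$, *upper*, and their transposes *lower*. The map $h\mapsto b_Lhb_L^{-1}$ multiplies the $(0,1)$ entry by $L^2$ and the other upper entries by $L$. It divides the lower entries by the same factors and fixes the rest.

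Let $P\subset H$ be the subgroup whose upper entries vanish. Define
$$Z(h)=h^{-1}E_{10}h/\|h^{-1}E_{10}h\|.$$
Then $Z(ph)=\pm Z(h)$ for $p\in P$. A *slab of width $\theta$* is a set $\{h\in H:|\xi(Z(h))|<\theta\}$, where $\xi$ is a unit linear functional on $\mathfrak h$. Slabs are left $P$-invariant.

We start with a nonlinear Loomis–Whitney inequality (compare [BCW]), proved by Christ's method of refinements [Ch].

**Lemma 3.1.** *Let $X_1,\dots,X_N\in\mathfrak h$ be unit vectors with $|\det(X_1,\dots,X_N)|\ge\delta>0$. For compact $A\subset H$, put $A_i=A\exp([-1,1]X_i)$. Then $|A|^{N-1}\ll\delta^{-N-1}\prod_i|A_i|$.*

*Proof.* By the inverse function theorem, for some $r\asymp\delta$ with $r\le1$, the map $\Xi(\mathbf s)=\exp(s_NX_N)\cdots\exp(s_1X_1)$ is injective on $[-r,r]^N$ and has Jacobian $\gg\delta$ there.

Assume $|A|>0$. Put $\alpha_i=r|A|/(2N|A_i|)$ and $A^{(0)}=A$. Let $A^{(i)}$ consist of those $h\in A^{(i-1)}$ for which
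$$|\{|s|\le r:h\exp(sX_i)\in A^{(i-1)}\}|\ge\alpha_i.$$
For any $h$, the set of $|s|\le r/2$ with $h\exp(sX_i)\in A^{(i-1)}\smallsetminus A^{(i)}$ has measure at most $\alpha_i$. It is empty unless $h\in A_i$. Integration over $h$ gives $|A^{(i-1)}\smallsetminus A^{(i)}|\le|A|/(2N)$.

Thus there is $h\in A^{(N)}$. The set of $\mathbf s\in[-r,r]^N$ with $h\Xi(\mathbf s)\in A$ has measure at least $\prod\alpha_i$. Hence $|A|\gg\delta\prod\alpha_i$, as required. ∎

For $S\subset H$, let $\mathcal R(S,K)$ be the set of $h\in H(K)$ with
$$|\{s\in[0,1]:v(s)h\in S\}|\ge1/K.$$
If $S$ is $P$-invariant and of size $\sigma$, counting pairs of points bounds $|\mathcal R|$ by about $\sigma^2$. Deleting a few slabs improves the exponent.

**Proposition 3.2.** *There is $C_0$ with the following property. Let $K\ge2$, $0<\sigma<1$ and $0<\eta\le1/(2N)$. Let $S=PS$ be a Borel set with $|S\cap H(K^{C_0})|\le\sigma$. One can delete from $S$ at most $\sigma^{-\eta}$ slabs of width $\theta=\sigma^{1/(4N^2)}$ so that the remaining set $S'$ satisfies*
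$$|\mathcal R(S',K)|\le K^C\sigma^{2+\eta/N}.$$

*Proof.* **Step 1.** As long as some slab of width $\theta$ meets what remains of $S\cap H(K^{C_0})$ in measure greater than $\sigma^{1+\eta}$, delete that slab. This stops after at most $\sigma^{-\eta}$ steps and leaves a set $S'=PS'$. Write $\mathcal R=\mathcal R(S',K)$.

**Step 2.** By Fubini's theorem there are $s_1,s_2\in[0,1]$, with $s_2-s_1\ge1/(4K)$, such that $v(s_1)h,v(s_2)h\in S'$ on a subset of $\mathcal R$ of measure at least $|\mathcal R|/(2K^2)$. Let $\mathcal R'$ be the left translate of this subset by $b_\lambda v(s_1)$, where $\lambda=(s_2-s_1)^{-1/2}$.

For $h\in\mathcal R'$, both $h$ and $v(1)h$ lie in $S'$. Moreover $v(s)h\in S'$ for a set of $s$ of measure at least $1/(2K)$ in the range $1/(4K)\le|s|\le4K$. For such $s$ and $r=1/s-1$,
$$v(1)h\exp(rh^{-1}E_{10}h)=v(1)(I+rE_{10})h\in Pv(s)h\subset S'.\tag{3.1}$$

Let $K_1$ be a sufficiently large fixed power of $K$, and put $S_1=S'\cap H(K_1)$. Let $\mathcal I$ be the set of $(g,h)\in S_1^2$ such that
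$$|\{|r|\le K_1:h\exp(rZ(g))\in S'\}|\ge1/K_1.$$

Modulo the Lie algebra of $P$, conjugation by $v(1)$ takes $E_{10},E_{1j},E_{j0}$ to $-E_{01},E_{0j},-E_{j1}$. So $(p,p')\mapsto pv(1)p'$ is a submersion $P\times P\to H$ at $(I,I)$. Fix a compactly supported probability measure on $P\times P$ whose image has bounded density.

By (3.1), $(p'^{-1}h,\,pv(1)h)\in\mathcal I$ for all $h\in\mathcal R'$ and all $(p,p')$ in the support. Integrating and substituting $h=p'g$ gives $|\mathcal R'|\ll|\mathcal I|$. Thus
$$|\mathcal R|\le K^C|\mathcal I|.\tag{3.2}$$
The choice of $K_1$ did not involve $C_0$, so we may require $K^{C_0}\ge2K_1^2$.

**Step 3.** For $\mathbf g=(g_1,\dots,g_N)\in S_1^N$, let $A(\mathbf g)$ be the set of $h$ with $(g_i,h)\in\mathcal I$ for all $i$. Hölder's inequality gives
$$|\mathcal I|^N\le\sigma^{N-1}\int_{S_1^N}|A(\mathbf g)|\,d\mathbf g.$$
By Step 1, the tuples in which some $Z(g_i)$ is at distance less than $\theta$ from the span of its predecessors have measure at most $N\sigma^{N+\eta}$. For these we use $|A(\mathbf g)|\le\sigma$.

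For the other tuples, apply Lemma 3.1 to compact subsets $A$ of $A(\mathbf g)$, with $X_i=Z(g_i)$ and $\delta=\theta^N$. If $h\in A_i$, then $h\exp(rX_i)\in S'\cap H(2K_1^2)$ for a set of $|r|\le K_1+1$ of measure at least $1/K_1$. Integration yields $|A_i|\le K^C\sigma$. Since $\theta^{-N(N+1)}\le\sigma^{-1/2}$, we obtain
$$|A(\mathbf g)|\le K^C\sigma^{(N-1/2)/(N-1)}\le K^C\sigma^{1+\eta}.$$
Altogether $|\mathcal I|^N\le K^C\sigma^{2N+\eta}$, and (3.2) finishes the proof. ∎

## 4. Equidistribution of horocycles

Let $\Gamma=H\cap SL_{n+1}(\mathbb Z)$. Identify $Y=H/\Gamma$ with $H\mathbb Z^{n+1}\subset X$, and let $\mu$ be its invariant probability measure. Write $\lambda(\Lambda)$ for the length of a shortest nonzero vector of $\Lambda$.

Minkowski reduction of the block $A$, followed by reduction of the other columns modulo $A\mathbb Z^{k+1}$, shows that for $\varepsilon\le1$,
$$\lambda(h\mathbb Z^{n+1})\ge\varepsilon\ \Longrightarrow\ h\Gamma\cap H(C\varepsilon^{-n})\ne\varnothing.\tag{4.1}$$
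Counting integer matrices shows that for $K\ge2$,
$$\#(h\Gamma\cap H(K))\le K^C.\tag{4.2}$$

Let $W\subset\operatorname{End}(\mathfrak h)$ be the span of $\operatorname{Ad}(H)$, with the action $h\cdot w=w\circ\operatorname{Ad}(h^{-1})$. Since $\Gamma$ is Zariski dense, the integral span $W_{\mathbb Z}$ of $\operatorname{Ad}(\Gamma)$ is a lattice in $W$. Put
$$\mathcal V=\textstyle\bigwedge W\oplus\bigwedge\mathbb R^{n+1}\oplus\bigwedge\mathbb R^{n+1},$$
with its natural $\Gamma$-invariant lattice $\mathcal V_{\mathbb Z}$. The last summand is needed only in §5.

**Theorem 4.1.** *Let $g\in H$ and $D\ge T\ge2$. Suppose that*
$$\max_{0\le s\le D}\|v(s)gw\|\ge T\quad\text{for every }w\in\mathcal V_{\mathbb Z}\text{ not fixed by }H.\tag{4.3}$$
*Then*
$$\frac1D\int_0^D\phi(v(s)g\Gamma)\,ds=\int_Y\phi\,d\mu+O(T^{-\kappa}\|\phi\|_{\rm Lip}).$$

We assume (4.3) throughout this section. The *density* of $\Omega\subset[0,D]$ is $|\Omega|/D$. For a given $L\ge1$, put
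$$g_*(s)=b_L^{-1}v(s)g,\qquad\mathcal H(s,K)=g_*(s)\Gamma\cap H(K).$$

**Lemma 4.2.** *Suppose that $(2L)^C\le T$, $K\ge2$ and $1/L\le\theta\le1$.*

(a) *The set of $s$ with $\mathcal H(s,K)=\varnothing$ has density $\ll K^{-\kappa}$.*

(b) *The set of $s$ for which $\mathcal H(s,K)$ meets a given slab of width $\theta$ has density at most $K^C\theta^\kappa$.*

*Proof.* All covolumes below are norms of polynomial maps of bounded degree, so they are good. A primitive subgroup of $\mathbb Z^{n+1}$ or $W_{\mathbb Z}$ may be represented by an $H$-fixed multivector. In that case its span is invariant and its covolume is unchanged by $g_*(s)$. Otherwise, by (4.3), the covolume of its image reaches $T(2L)^{-C}$. So (a) follows from (4.1) and Lemma 2.2 with $\mathbb F=\mathbb Q$ and $\rho=1$.

For (b) we may assume that $\theta$ is small. Let $\xi$ define the slab, and put $\ell(w)=\xi(w(E_{10}))$ for $w\in W$. The conjugates of $E_{10}$ span $\mathfrak h$, so $\|\ell\|\asymp1$. Give $W$ the norm
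$$\|w\|_\theta^2=\|w\|^2+\theta^{-2}\ell(w)^2.$$
For a primitive subgroup $\Delta\subset W_{\mathbb Z}$, let $d(\Delta)$ be the maximum over $s\in[0,D]$ of the covolume of $g_*(s)\Delta$ in this norm, with $d(\{0\})=1$.

Put $\rho=\theta^{-1/(2\dim W)}$. As in the construction of the Harder–Narasimhan filtration, choose $\Delta_0$ minimizing $\rho^{-\operatorname{rk}\Delta}d(\Delta)$. Then $d(\Delta_0)\le\theta^{-1/2}$. By the first paragraph, its span $W_0$ is invariant and its covolume is constant. Also $W_0\ne W$, because $d(W_{\mathbb Z})\asymp\theta^{-1}$.

By minimality, the action of $g_*(s)$ on $W/W_0$, with the quotient norm and lattice, satisfies the hypothesis of Lemma 2.2 with this $\rho$. Suppose $h=g_*(s)\gamma\in H(K)$ lies in the slab. Then $\|h\cdot\mathrm{id}\|_\theta\le K^C$. The $H$-orbit of the lattice vector $\gamma\cdot\mathrm{id}$ spans $W$, so this vector is not in $W_0$. By Lemma 2.2, such $s$ have density $\ll(K^C/\rho)^\kappa$. ∎

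We measure sets of times by thickening the corresponding parts of the orbit. The matrix norm
$$\|h\|_L=\max(\|h\|,\|b_L^{-1}hb_L\|)$$
is submultiplicative, and $\|h^{-1}\|_L\le\|h\|_L^n$ on $H$. Put
$$B_L(\varepsilon)=\{h\in H:\|h-I\|_L<\varepsilon\},\qquad\mu_L(\Omega)=\mu\big(B_L(1)v(\Omega)g\Gamma\big).$$
For $K\ge2$, a maximal $(K+1)^{-n-1}$-separated subset of $B_L(K)$, in the norm $\|\cdot\|_L$, has at most $K^C$ elements. Hence $B_L(K)$ is covered by $K^C$ left translates of $B_L(1/K)$. For every $Y'\subset Y$ it follows that
$$\mu(B_L(K)Y')\le K^C\mu(B_L(1/K)Y').\tag{4.4}$$

Next let $h\in B_L(\varepsilon)$ with $\varepsilon\le1/2$. Put $\beta=h_{11}/h_{00}$, so that $\beta\in[1/3,3]$ and $\beta=1+O(\varepsilon)$. Then
$$v(s)h\in B_L(C\varepsilon)\,v(\beta s)\qquad(|s|\le L).\tag{4.5}$$
Indeed, the lower entries of $v(s)hv(-\beta s)$ are those of $h$. Its $(0,1)$ entry is $h_{01}-\beta s^2h_{10}$, and every other entry changes by $O(\varepsilon)$.

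The next lemma says that squaring $L$ more than squares the measure.

**Lemma 4.3.** *There are $\eta,C_1>0$ with the following property. Let $K,L\ge2$, and let $\Omega$ have density at least $1/K$. Suppose that*
$$\mu_L(\Omega)\le\sigma,\qquad L^{-2N-1}\le\sigma\le K^{-C_1},\qquad L^{C_1}\le T.$$
*Then some $\Omega'\subset\Omega$ of density at least $1/(4K)$ satisfies $\mu_{L^2}(\Omega')\le\sigma^{2+\eta}$.*

*Proof.* The constant $C_1$ is chosen last. By Lemma 4.2(a) there is a fixed power $K_1$ of $K$ such that $\mathcal H(s,K_1)\ne\varnothing$ outside a set of density $1/(4K)$. Put
$$\mathcal O=b_L^{-1}B_L(1)b_L,\qquad S=P\,\mathcal O\bigcup_{s\in\Omega}\mathcal H(s,4K_1).$$
If an element $poh$ of $S$ lies in $H(M)$, then $\|p\|\le(MK)^C$. Since $p$ has no upper entries, $\|b_Lpb_L^{-1}\|_L\ll\|p\|$. Hence $b_Lpoh\Gamma\in B_L((MK)^C)v(\Omega)g\Gamma$. By (4.2) and (4.4),
$$|S\cap H(M)|\le(MK)^C\sigma.$$

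Let $\kappa\le1$ be the exponent in Lemma 4.2(b). Apply Proposition 3.2 to $S$ with parameters $K_2=72KK_1$, $\sigma'=K^C\sigma$ and $\eta_0=\kappa/(8N^2)$. The deleted slabs have width $\theta\ge L^{-1/2}$, and the remaining set $S'$ satisfies
$$|\mathcal R(S',K_2)|\le K^C\sigma^{2+\eta_0/N}.\tag{4.6}$$

Let $\Omega_1$ consist of those $s\in\Omega$ for which $\mathcal H(s,K_1)\ne\varnothing$ and $\mathcal H(s,4K_1)$ misses the same slabs with their widths doubled. By Lemma 4.2(b), the second condition removes density at most $K^C\sigma^{\eta_0}\le1/(4K)$. So $\Omega_1$ has density at least $1/(2K)$.

For $o\in\mathcal O$, the matrices $o^{\pm1}$ are bounded and their upper entries are $O(1/L)$. Thus $Z(oh)=\pm Z(h)+O(K^C/L)$ for $h\in H(4K_1)$. This error is less than $\theta$, since $K^{C_1}\le L^{2N+1}$. Therefore
$$\mathcal O\,\mathcal H(s,4K_1)\subset S'\qquad(s\in\Omega_1).\tag{4.7}$$

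Let $\Omega'$ be the set of $s\in\Omega_1$ with $|\Omega_1\cap[s,s+L^2/3]|\ge L^2/(24K)$. An interval of length $L^2/3$ meets $\Omega_1\smallsetminus\Omega'$ in measure at most $L^2/(24K)$. At most $6D/L^2$ such intervals cover $[0,D]$. So $\Omega'$ has density at least $1/(4K)$.

Take $s\in\Omega'$, $h=g_*(s)\gamma\in H(K_1)$ and $h_1\in B_{L^2}(\varepsilon_0)$, where $\varepsilon_0$ is a small constant. Note that $B_{L^2}(\varepsilon)\subset B_L(C\varepsilon)$. So (4.5), with $L^2$ in place of $L$, gives for $0\le r\le1$
$$v(r)\,b_L^{-1}h_1b_L\,h\in\mathcal O\,v(\beta r)h=\mathcal O\,g_*(s+\beta rL^2)\gamma.$$
Here $\|v(\beta r)h\|\le4K_1$, and $s+\beta rL^2\in\Omega_1$ for a set of $r$ of measure at least $1/(72K)$. By (4.7), $b_L^{-1}h_1b_Lh\in\mathcal R(S',K_2)$. Consequently
$$b_L^{-1}B_{L^2}(\varepsilon_0)v(\Omega')g\Gamma\subset\mathcal R(S',K_2)\Gamma.$$
Now (4.4) and (4.6) give the lemma with $\eta=\eta_0/(2N)$. ∎

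To start the iteration we need a standard spectral estimate. If $\int\phi\,d\mu=0$, then
$$\Big|\int_Y\phi(v(s)z)\phi(z)\,d\mu(z)\Big|\ll(1+|s|)^{-1/2}\|\phi\|_{\rm Lip}^2.\tag{4.8}$$
Indeed, a unitary representation of $SL_2(\mathbb R)\ltimes\mathbb R^2$ without $\mathbb R^2$-fixed vectors is tempered on $SL_2(\mathbb R)$ [HT, Chapter V, §3].

If $k\ge2$, take the $\mathbb R^2$ generated by $E_{02},E_{12}$. By the Mautner phenomenon it fixes only the constants. If $k=1$, apply the same fact successively to the $n-1$ normal subgroups $\mathbb R^2$. What remains is $L^2_0(SL_2(\mathbb R)/SL_2(\mathbb Z))$, which is also tempered. Finally, the $L^2$-norms of the $SO(2)$-components of $\phi$ have sum $O(\|\phi\|_{\rm Lip})$. So (4.8) follows from the bound for tempered matrix coefficients.

*Proof of Theorem 4.1.* Assume that $\int\phi\,d\mu=0$, that $\|\phi\|_{\rm Lip}\le1$, and that the orbit average is at least $3/K$, with $K\ge2$. It suffices to reach a contradiction when $T$ exceeds a large fixed power of $K$.

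Put $L_0=K^A$, where $A$ is a large constant, and let
$$\bar\phi(z)=\frac1{L_0}\int_0^{L_0}\phi(v(s)z)\,ds.$$
The orbit average of $\bar\phi$ is at least $3/K-2L_0/D\ge2/K$. Using Lemma 4.2(a) with $L=1$, we find $\Omega_0$ of density at least $1/(2K)$ on which $\bar\phi(v(s)g\Gamma)\ge1/K$ and $v(s)g\Gamma$ meets $H(K^C)$.

By (4.5), $\bar\phi\ge1/(2K)$ on $B_{L_0}(1/(CK))v(\Omega_0)g\Gamma$. By (4.8), $\|\bar\phi\|_2^2\ll L_0^{-1/2}$. Chebyshev's inequality and (4.4) give
$$\mu_{L_0}(\Omega_0)\le K^CL_0^{-1/2}\le L_0^{-1/4}.$$

Put $L_j=L_0^{2^j}$ and $\gamma_j=\frac14(1+\eta/2)^j$. Let $j$ be the first index with $\gamma_j>2N+1$; it is bounded in terms of $n$. If $A$ is large and $T\ge L_j^{C_1}$, we may apply Lemma 4.3 $j$ times. This gives a nonempty $\Omega_j\subset\Omega_0$ with $\mu_{L_j}(\Omega_j)\le L_j^{-\gamma_j}<L_j^{-2N-1}$.

On the other hand, $B_{L_j}(1)$ contains the ball of radius $L_j^{-2}$ about $I$. By (4.2), $\mu_{L_j}(\Omega_j)\ge K^{-C}L_j^{-2N}$. For large $A$ this is a contradiction. ∎

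## 5. Proof of Theorem 1.3

Rotate the parameters so that $\partial_1f_i(x_0)\ne0$ for all $i$. Choose a ball $V_0\Subset U$ about $x_0$ on which these derivatives are bounded away from zero, and on which the linear combinations of $1,f_1,\dots,f_n$ are $(C,\alpha)$-good, with $\alpha=1/(dl)$. Let $V\Subset V_0$ be a cube about $x_0$.

By goodness on $V_0$ and linear independence, every ball $B\subset V_0$ satisfies
$$\sup_B\Big|c_0+\sum c_if_i\Big|\gg|B|^{1/\alpha}\max_{0\le i\le n}|c_i|.\tag{5.1}$$

Until the last step of the proof, assume that
$$t_1\ge\dots\ge t_k,\qquad t_{k+1}=\dots=t_n=0,$$
and that $t_k$ is large. Put $r=2^{-\alpha t_k/(2d)}$ and $L=r^{-1/4}$. Divide $V$ into equal cubes of side $\asymp r$. Let $B$ be the ball circumscribed about one of them, with center $x_B$.

Following [Sh], define a bounded element $z\in H$ and two maps into $H$ by
$$z=I+\sum_{i\ge2}2^{t_i-t_1}\frac{\partial_1f_i(x_B)}{\partial_1f_1(x_B)}E_{1i},\qquad g(x)=za_{\mathbf t}u(\mathbf f(x)),\qquad g_*(x)=b_L^{-1}g(x).$$
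Every $g(x')g(x)^{-1}$ has the form $u(\mathbf y)$. Let $x\in B$, and obtain $x'$ by adding $s\,2^{-t_0-t_1}/\partial_1f_1(x_B)$ to its first coordinate. Since $\mathbf f\in C^2$,
$$g(x')=u(O(rs))\,v(s)g(x)\qquad(0\le s\le L^2).\tag{5.2}$$

Let $\omega=\sum\omega_Je_J\in\bigwedge^j\mathbb C^{n+1}$, with $j\ge1$. The coordinates of $g(x)\omega$ are linear combinations of $1,f_1,\dots,f_n$. Thus the norm of any fixed linear image of $g(x)\omega$ is good.

For $I\subset\{1,\dots,n\}$, the coefficient of $e_0\wedge e_I$ in $a_{\mathbf t}u(\mathbf f(x))\omega$ is
$$2^{\,t_0-\sum_{i\in I}t_i}\Big(\omega_{\{0\}\cup I}+\sum_{1\le i\le n,\ i\notin I}\pm\,\omega_{\{i\}\cup I}f_i(x)\Big).$$
Suppose $J\not\supset\{0,\dots,k\}$, and take $I=J\smallsetminus\{\min J\}$. Then the first factor is at least $2^{t_k}$. Since $2^{t_k}r^{d/\alpha}=2^{t_k/2}\ge L^4$, (5.1) gives
$$\sup_{x\in B}\|g(x)\omega\|\ge L^2|\omega_J|\qquad(J\not\supset\{0,\dots,k\}).\tag{5.3}$$

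We must verify (4.3), with $D=L^2$, for most $g(x)$. For $w\in\mathcal V$ write
$$\|w\|_x=\max_{0\le s\le L^2}\|v(s)g(x)w\|,\qquad\mathfrak s_w=\{X\in\mathfrak h:Xw=0\}.$$
For general $w$, the function $\|g(x)w\|$ need not be good. We therefore replace $w$ by a vector or bivector attached to $\mathfrak s_w$.

Call a subalgebra of $\mathfrak h$ *reducible* if it preserves a line in $\mathbb C^{n+1}$ or a nonzero proper subspace of $\mathbb C^{k+1}$. This property is invariant under conjugation by $H$.

**Lemma 5.1.** *Let $\mathfrak s\subsetneq\mathfrak h$ be a rational subalgebra that is not reducible. If its image $\bar{\mathfrak s}$ in $\mathfrak{sl}_{k+1}$ contains a matrix of rank one, then $k\ge3$ and $\mathfrak s$ annihilates a nonzero element of $\bigwedge^2\mathbb Q^{k+1}$.*

*Proof.* Suppose first that $\bar{\mathfrak s}=\mathfrak{sl}_{k+1}$. The kernel of $\mathfrak s\to\bar{\mathfrak s}$ is then a proper submodule of $\operatorname{Hom}(\mathbb R^{n+1}/\mathbb R^{k+1},\mathbb R^{k+1})$, so it annihilates some $e\notin\mathbb R^{k+1}$. The action on $\mathbb R^{k+1}+\mathbb Re$ factors through $\mathfrak{sl}_{k+1}$. By complete reducibility it has an invariant line, contrary to the hypothesis.

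Thus $\bar{\mathfrak s}_{\mathbb C}$ is a proper irreducible subalgebra of $\mathfrak{sl}_{k+1}(\mathbb C)$. We use the classical theorem that an irreducible subalgebra of $\mathfrak{sl}_{k+1}(\mathbb C)$ containing a nilpotent of rank one is either the whole algebra or a symplectic algebra $\mathfrak{sp}_{k+1}$ (see [Ka, Chapter 1]). The invariant bivector can be taken rational, since it solves a rational linear system. ∎

For $2\le M\le L$, let $\mathcal E(M)$ be the set of $x\in B$ for which at least one of the following holds:

- $g_*(x)\Gamma$ misses $H(M)$;
- $\|w\|_x\le M$ for some $w\in\mathcal V_{\mathbb Z}$ with $\mathfrak s_w$ reducible.

**Lemma 5.2.** $|\mathcal E(M)|\ll(M^{-\kappa}+M^CL^{-\kappa})|B|$.

*Proof.* A decomposable multivector either has a nonzero coordinate as in (5.3), or represents a subspace containing $\mathbb C^{k+1}$ and is fixed by $H$. So Lemma 2.2 over $\mathbb Q$, together with (4.1), bounds the first alternative by $O(M^{-\kappa}|B|)$.

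**Step 1.** Suppose that $h=g_*(x)\gamma\in H(M)$, and that $w\in\mathcal V_{\mathbb Z}$ is any vector with $\|w\|_x\le M$. Put $w'=\gamma^{-1}w$. Then $\|b_Lv(s)hw'\|\le M$ for $0\le s\le1$.

Decompose $\mathcal V$ under the upper left $SL_2$. On a nontrivial irreducible summand, the highest weight coordinate of $v(s)hw'$ is a polynomial in $s$. Up to constants, its coefficients are the coordinates of that component of $hw'$, and $b_L$ multiplies it by at least $L$. Hence $\|hw'\|\ll M$, and $\|Ehw'\|\ll M/L$ for $E=E_{01},E_{10}$.

The map $X\mapsto Xw'$ has a rational matrix with bounded denominators and entries at most $M^C$. Its nonzero singular values are therefore at least $M^{-C}$. Thus
$$\|w'\|\le M^C,\qquad\operatorname{dist}(h^{-1}Eh,\mathfrak s_{w'})\le M^C/L\quad(E=E_{01},E_{10}).\tag{5.4}$$

**Step 2.** We use the following observation.

$(*)$ *The value of a fixed semialgebraic function, defined over $\mathbb Q$, at an integer point of norm at most $M^C$ is a root of a nonzero integer polynomial of bounded degree with coefficients at most $M^{C'}$.*

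To see this, describe the graph by the signs of finitely many integer polynomials, and substitute the point. One of the resulting nonzero polynomials must vanish at the value, since otherwise nearby numbers would satisfy the same sign conditions.

Now let $\mathfrak s_{w'}$ be reducible, with invariant subspace $\mathcal U$ as in the definition. Choose $0\ne F\in\mathcal U$. If $\mathcal U$ is not a line, also choose $0\ne F'\in\mathbb C^{k+1}$ annihilating $\mathcal U$ under the standard bilinear pairing.

By semialgebraic choice [vdD, Chapter 6], these vectors can be taken to be semialgebraic functions of $w'$ over $\mathbb Q$. Apply $(*)$ and clear denominators. The coordinates become algebraic integers in a field $\mathbb F$ of bounded degree, with all conjugates at most $M^C$. The field is determined by $w'$, so at most $M^C$ fields occur.

By (5.4), $\operatorname{dist}(Ey,h\mathcal U)\le M^CL^{-1}\|y\|$ for $y\in h\mathcal U$. Since $E_{10}y=y_0e_1$ and $E_{01}E_{10}y=y_0e_0$, it follows that
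$$|(hF)_0|\operatorname{dist}(e_i,h\mathcal U)\le M^C/L\qquad(i=0,1).$$
If $\mathcal U$ is a line, one of these distances is at least $1/2$. Otherwise let $\check h$ denote the inverse transpose of the $SL_{k+1}$ block of $h$. Then $|(\check hF')_0|\le M^C\operatorname{dist}(e_0,h\mathcal U)$. In all cases,
$$|(hF)_0|\le M^CL^{-1/2}\quad\text{or}\quad|(\check hF')_0|\le M^CL^{-1/2}.\tag{5.5}$$

**Step 3.** Fix $\mathbb F$. Define heights on $\mathbb F^{n+1}$ by taking $h_\sigma=g_*$ for $\sigma\ne\mathrm{id}$, and
$$h_{\rm id}=\operatorname{diag}(L^{1/2},1,\dots,1)\,g_*.$$
These heights are products of good functions.

If $\omega$ represents a subspace containing $\mathbb F^{k+1}$, then $\operatorname{ht}_x(\omega)\ge L^{1/2}$. Any other nonzero decomposable $\omega$ has a coordinate $\omega_J\ne0$ as in (5.3). Applying (5.3) to every conjugate gives
$$\sup_B\operatorname{ht}_x(\omega)\gg L\,|\operatorname{Nm}\omega_J|/\operatorname{Nm}\mathfrak a_\omega\ge L.$$
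So Lemma 2.2 applies with $\rho=L^{-0}L^{1/(2n+2)}=L^{1/(2n+2)}$. The first alternative in (5.5) implies $\operatorname{ht}_x(\gamma F)\le M^C$. It therefore occurs on a set of measure $\ll M^CL^{-\kappa}|B|$.

For the second alternative, use $\check g_*$ on $\mathbb F^{k+1}$ and the vector $\check\gamma F'$. Hodge duality identifies the action of $\check g_*$ on $\bigwedge^j\mathbb C^{k+1}$ with that of $g_*$ on $\bigwedge^{k+1-j}\mathbb C^{k+1}$. So goodness and the same lower bounds hold. Summing over the fields completes the proof. ∎

The symplectic case is handled by linearization, as in Dani and Margulis [DM].

**Proposition 5.3.** *There is $C_2\ge1$ such that the following holds for $T\ge2$ with $T^{C_2}\le L$. Outside a subset of $B$ of measure $O(T^{-\kappa}|B|)$, every $w\in\mathcal V_{\mathbb Z}$ not fixed by $H$ satisfies $\|w\|_x\ge T$.*

*Proof.* Suppose that $x\notin\mathcal E(T)$ and that $\|w\|_x<T$ for such a $w$. Take $h,\gamma,w'$ as in (5.4), with $M=T$. The algebra $\mathfrak s_{w'}$ is proper and not reducible.

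By (5.4), the distance from $\bar{\mathfrak s}_{w'}$ to the compact set of unit matrices of rank one is at most $T^C/L$. By $(*)$ this distance is either zero or at least $T^{-C}$. For large $C_2$ it is zero.

Lemma 5.1 and Cramer's rule give $k\ge3$ and a primitive $\omega'\in\bigwedge^2\mathbb Z^{k+1}$, of norm at most $T^C$, annihilated by $\mathfrak s_{w'}$. By (5.4), $h\omega'$ is within $T^C/L$ of an $SL_2$-fixed vector. The operator $b_L$ has norm $L$ on bivectors. So $\omega_x=\gamma\omega'$ satisfies $\|\omega_x\|_x\le T_1$, where $T_1\ge T$ is a fixed power of $T$.

Let $\mathcal F$ be the set of $x\in B\smallsetminus\mathcal E(CT_1^2)$ that admit such a primitive $\omega_x$. By Lemma 5.2, it remains to bound $|\mathcal F|$.

For $x\in\mathcal F$, let $B_x$ be the largest ball centered at $x$ on which $\|g(\cdot)\omega_x\|\le T_1^2$. By (5.3), $B_x\subset3B$, and the supremum on $B_x$ equals $T_1^2$.

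On $\bigwedge^2\mathbb R^{n+1}$ we have $v(s)=1+sE_{01}$ and $E_{01}u(\mathbf y)=E_{01}$. Hence $E_{01}g(x')\omega_x$ does not depend on $x'$. It follows that $\|\omega_x\|_{x'}\ll T_1^2$ throughout $B_x$.

Let $x'\in\mathcal F\cap B_x$. If $\omega_x$ and $\omega_{x'}$ were not proportional, some nonzero complex combination of them would be degenerate. Its support would be a nonzero proper subspace of $\mathbb C^{k+1}$, invariant under their common annihilator. The vector $(0,\omega_x,\omega_{x'})\in\mathcal V_{\mathbb Z}$ would then place $x'$ in $\mathcal E(CT_1^2)$, which is impossible.

Thus $\omega_{x'}=\pm\omega_x$, and $\|g(x')\omega_x\|\le T_1$. Goodness gives $|\mathcal F\cap B_x|\ll T_1^{-\alpha}|B_x|$. Besicovitch's covering theorem now yields $|\mathcal F|\ll T_1^{-\alpha}|B|$. ∎

*Proof of Theorem 1.3.* Put $\phi_z(\Lambda)=\phi(z^{-1}\Lambda)$. In (5.2) we have $rs\le L^{-2}$ and $\|x'-x\|\ll L^{-2}r$. So on our small cube, the average of $\phi(a_{\mathbf t}\Lambda_{\mathbf f(x)})=\phi_z(g(x)\Gamma)$ differs by $O(L^{-2}\|\phi\|_{\rm Lip})$ from the average of
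$$L^{-2}\int_0^{L^2}\phi_z(v(s)g(x)\Gamma)\,ds.$$
Apply Proposition 5.3 and Theorem 4.1 with $T=L^{1/C_2}$ and $D=L^2$. The oscillation of $\psi$ on the cube is $O(r\|\psi\|_{\rm Lip})$. Summing over the cubes gives
$$\int_V\psi(x)\phi(a_{\mathbf t}\Lambda_{\mathbf f(x)})\,dx=\int_V\psi\,dx\int_Y\phi\,d\mu+O\big(2^{-\kappa t_k}\|\psi\|_{\rm Lip}\|\phi\|_{\rm Lip}\big).\tag{5.6}$$
For bounded $t_k$ this is trivial.

The proof is uniform over the translates $\mathbf f+\mathbf y$, $\mathbf y\in[0,1]^n$. Averaging over them with $\psi=1$, and using the periodicity of $\Lambda_{\mathbf y}$, shows that $\int_Y\phi\,d\mu$ may be replaced in (5.6) by $\int_{[0,1]^n}\phi(a_{\mathbf t}\Lambda_{\mathbf y})\,d\mathbf y$.

Now let $\mathbf t$ be arbitrary. After permuting coordinates, $t_1\ge\dots\ge t_n\ge0$. With $\kappa\le1$ as in (5.6), put $\beta=\kappa/(2n+2)$. Take the largest $k$ with $t_k\ge\beta^{k-1}t_1$, so that $t_i\le\beta t_k$ for $i>k$.

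Write $\mathbf t=\mathbf t'+\mathbf t''$, where $\mathbf t'$ retains the first $k$ coordinates. Then $\|\phi\circ a_{\mathbf t''}\|_{\rm Lip}\le2^{\kappa t_k/2}\|\phi\|_{\rm Lip}$. The case already proved, applied to $\mathbf t'$ and $\phi\circ a_{\mathbf t''}$, gives the theorem with $c_1=\kappa\beta^{n-1}/2$. ∎

## 6. Completion of the proof and concluding remarks

**6.1.** *Reduction of Theorem 1.1 to Theorem 1.3.* If $m=1$, then $\mathbf f$ is a submersion near almost every point, so it suffices to treat the identity map. We may therefore assume $m\ge2$.

The gradient of a $C^1$ function vanishes almost everywhere on its zero set. Hence all derivatives of $f_i$ of orders $1,\dots,m$ vanish almost everywhere on $\{\nabla f_i=0\}$. By nondegeneracy this set is null, so we may work in a neighborhood $V$ given by Theorem 1.3.

Split the vectors $\mathbf q$ according to the signs $-,0,+$ of their coordinates. Subtuples of $\mathbf f$ are nondegenerate, so it suffices to count $\mathbf q\in\mathbb N^n$. For $n=1$ the result is (1.2). Assume $n\ge2$, and restrict all sums to $\mathbb N^n$.

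**Step 1: estimates in the ambient space.** Let $\operatorname{vol}$ be the product of Lebesgue and counting measure on $\mathbb A=\mathbb R\times\mathbb Z^n$. Each $\Lambda_{\mathbf y}$ has covolume $1$ in $\mathbb A$. For finite $A\subset\mathbb N^n$, put
$$\mathcal D_A=\{(\xi,\mathbf q):\mathbf q\in A,\ |\xi|\le\Psi(\mathbf q)\},\qquad\mathcal N_A(\mathbf y)=\#(\Lambda_{\mathbf y}\cap\mathcal D_A),$$
$$\Sigma_A=\operatorname{vol}\mathcal D_A,\qquad\Sigma_A^*=\sum_{\mathbf q\in A}2\Psi(\mathbf q)\,\tau(\gcd\mathbf q),$$
where $\tau$ is the divisor function. As in [S1],
$$\int_{[0,1]^n}\mathcal N_A=\Sigma_A,\qquad\int_{[0,1]^n}(\mathcal N_A-\Sigma_A)^2\ll\Sigma_A^*.\tag{6.1}$$
Indeed, the events (1.1) are independent for non-parallel vectors. For $a\mathbf q_0$ and $b\mathbf q_0$, with $\mathbf q_0$ primitive and $a\le b$, their covariance is $O(\Psi(b\mathbf q_0)\gcd(a,b)/b)$. Finally, $\sum_{a\le b}\gcd(a,b)\le b\,\tau(b)$.

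By monotonicity, $e^n\Psi(e\mathbf q)$ is at most the sum of $\Psi$ over $\prod(eq_i-e,eq_i]$. Since $\sum e^{-n}<\infty$, we get the first of the following estimates; the second is immediate from monotonicity:
$$\Sigma^*_{[1,Q]^n}\ll\Sigma(Q),\qquad\Sigma(2Q)\ll\Sigma(Q).\tag{6.2}$$

For $\mathbf t\in\mathbb Z_{\ge0}^n$, let
$$R_{\mathbf t}=\mathbb N^n\cap\prod[2^{t_i},2^{t_i+1}),\qquad m_{\mathbf t}=2^{t_0}\Psi(2^{t_1},\dots,2^{t_n}).$$
Then $\Sigma^*_{R_{\mathbf t}}\ll m_{\mathbf t}$. Comparing $m_{\mathbf t}$ with the sum of $\Psi$ over $\prod(2^{t_i-1},2^{t_i}]$ gives, for $c>0$,
$$\sum_{2^{\|\mathbf t\|}\le Q}2^{-c\|\mathbf t\|}m_{\mathbf t}\ll\sum_{\|\mathbf q\|\le Q}\Psi(\mathbf q)\|\mathbf q\|^{-c}.\tag{6.3}$$

For $\eta>0$ and $0<\rho<1$, let $F(\eta,\rho)\subset\mathbb A$ be the box $|\xi|\le\eta2^{-t_0}$, $|q_i|\le\rho2^{t_i}$. Let $\partial\mathcal D_A$ consist of the $w\in\mathbb A$ for which $w+F(\eta,\rho)$ meets both $\mathcal D_A$ and its complement. If $A$ is a box in $R_{\mathbf t}$, or a difference of two such boxes, then
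$$\operatorname{vol}(\partial\mathcal D_A)\ll\eta+\rho\,m_{\mathbf t}.\tag{6.4}$$

It is enough to check this for a box. Let $b_i=\lfloor\rho2^{t_i}\rfloor$. Thickening in the $\xi$ direction contributes $O(\eta)$ in total. There are $O(\rho2^{t_0})$ vectors $\mathbf q$ for which $\mathbf q+\prod[-b_i,b_i]$ has integer points both inside and outside $A$, and they contribute $O(\rho m_{\mathbf t})$. Each interior $\mathbf q$ contributes $2\Psi(\mathbf q-\mathbf b)-2\Psi(\mathbf q+\mathbf b)$, and this sum telescopes to $O(\rho m_{\mathbf t})$.

Lastly, (1.3) implies that for almost all $x$ and all $\varepsilon>0$,
$$\lambda(a_{\mathbf t}\Lambda_{\mathbf f(x)})\gg_{x,\varepsilon}2^{-\varepsilon\|\mathbf t\|}\qquad(\mathbf t\in[0,\infty)^n).\tag{6.5}$$
This is because a nonzero vector of length $\lambda<1$ yields $\mathbf q\ne0$ with $\Pi_+(\mathbf q)\le2^{t_0}$ and $|\langle\mathbf f(x)\mathbf q\rangle|\le\lambda2^{-t_0}$. The same holds for all subtuples of $\mathbf f$.

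Fix a small $\delta>0$, to be chosen in Step 4. Write $j=\|\mathbf t\|$, and discard $\mathbf t=0$. Call $\mathbf t$ *heavy* if $m_{\mathbf t}>2^{\delta j}$, and *light* otherwise.

**Step 2: heavy boxes.** Put $c=\delta/(2n+2)$ and $\rho=2^{-cj}$. Keep the coordinates with $\rho^22^{t_i}\ge1$, and for these define $t_i'$ by $2^{t_i'}=\rho^22^{t_i}$. Then $2^{t_0'}\ge\rho^{2n}2^{t_0}$.

By (6.5) and Minkowski's second theorem, the lattice associated with $\mathbf t'$ and this subtuple has covering radius at most $1/\rho$ when $j$ is large. Hence $F(\rho^{-2n-1},\rho)+\Lambda_{\mathbf f(x)}$ contains $\mathbb R\times\{0\}$, and so equals $\mathbb A$. The box $F(\rho^{-2n-1},\rho)$ therefore contains a fundamental domain.

For $A=R_{\mathbf t}\cap[1,Q]^n$ we conclude that
$$|\mathcal N_A(\mathbf f(x))-\Sigma_A|\le\operatorname{vol}(\partial\mathcal D_A)\ll\rho^{-2n-1}+\rho m_{\mathbf t}\ll\rho m_{\mathbf t}.$$
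By (6.3), the total error from heavy boxes is allowed in (1.4).

**Step 3: smoothing the light boxes.** Cut each interval $[2^j,2^{j+1})$ into $2^{\lceil2\delta j\rceil}$ equal parts. Number all the parts in increasing order by $\nu$, and let $j(\nu)$ be the corresponding $j$.

For light $\mathbf t$ with $\|\mathbf t\|=j(\nu)$, let $A=A(\mathbf t,\nu)$ consist of the $\mathbf q\in R_{\mathbf t}$ with $\|\mathbf q\|$ in part $\nu$. Then $\Sigma_A\ll2^{-2\delta j}m_{\mathbf t}\le2^{-\delta j}$.

Put $M=2^{51(n+1)\delta j}$ and $\rho=M^{-2}$. Using distances in the supremum norm, define on $\mathbb R^{n+1}$
$$h^+=\max\big(0,\,1-\rho^{-1}\operatorname{dist}(\cdot,a_{\mathbf t}\mathcal D_A)\big),\qquad h^-=\min\big(h^+,\,\rho^{-1}\operatorname{dist}(\cdot,a_{\mathbf t}(\mathbb A\smallsetminus\mathcal D_A))\big).$$
On $\mathbb A$ we have $h^-\circ a_{\mathbf t}\le1_{\mathcal D_A}\le h^+\circ a_{\mathbf t}$. Equality holds outside $\partial\mathcal D_A$, taken with respect to $F(\rho,\rho)$. Define functions on $X$ by
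$$\chi_j(\Lambda)=\min\big(1,\max(0,2^{50\delta j}\lambda(\Lambda)-1)\big),\qquad\phi^\pm_{\mathbf t,\nu}(\Lambda)=\chi_j(\Lambda)\sum_{w\in\Lambda}h^\pm(w).$$

The functions $h^\pm$ are supported in a ball of radius $O(2^{\delta j})$. So, near the support of $\chi_j$, the sum has $O(M)$ nonzero terms, and $\|\phi^\pm_{\mathbf t,\nu}\|_{\rm Lip}\ll M^4$. By (6.5), for almost all $x$ and all large $j$,
$$\phi^-_{\mathbf t,\nu}(a_{\mathbf t}\Lambda_{\mathbf f(x)})\le\mathcal N_A(\mathbf f(x))\le\phi^+_{\mathbf t,\nu}(a_{\mathbf t}\Lambda_{\mathbf f(x)}).\tag{6.6}$$

Fix one of the two signs and drop it from the notation. Put $\mathcal N_A'(\mathbf y)=\chi_j(a_{\mathbf t}\Lambda_{\mathbf y})\mathcal N_A(\mathbf y)$. With norms taken on $[0,1]^n$,
$$\|\phi_{\mathbf t,\nu}(a_{\mathbf t}\Lambda_{\mathbf y})-\mathcal N_A'\|_2\ll2^{-25\delta j},\qquad\|\mathcal N_A-\mathcal N_A'\|_1\ll2^{-24\delta j}.\tag{6.7}$$
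The first difference is $O(M)$ pointwise, and by (6.4) its $L^1$-norm is $O(\rho2^{\delta j})$. For the second, summation over $|q_i|\le2^{t_i}$ shows that $\lambda(a_{\mathbf t}\Lambda_{\mathbf y})<\varepsilon$ on a set of measure $O(\varepsilon)$. Now apply the Cauchy–Schwarz inequality, noting that $\|\mathcal N_A\|_2\ll2^{\delta j}$ by (6.1).

**Step 4: variance on the manifold.** With sums over light $\mathbf t$ of norm $j(\nu)$, set
$$X_\nu(x)=\sum_{\mathbf t}\phi_{\mathbf t,\nu}(a_{\mathbf t}\Lambda_{\mathbf f(x)}),\qquad e_\nu=\sum_{\mathbf t}\Sigma_{A(\mathbf t,\nu)},\qquad e_\nu^*=2^{-3\delta j(\nu)}+\sum_{\mathbf t}\Sigma^*_{A(\mathbf t,\nu)}.$$
Then $e_\nu\le e_\nu^*$ and $e_\nu\ll1$. We claim that for every finite interval $I$ of indices,
$$\int_V\Big(\sum_{\nu\in I}(X_\nu-e_\nu)\Big)^2dx\ll\sum_{\nu\in I}e_\nu^*.\tag{6.8}$$

For each $J=1,2,4,\dots$, divide $\{J\le\|\mathbf t\|<2J\}$ into $O_\delta(1)$ pieces of diameter at most $\delta J$. This divides the pairs $(\mathbf t,\nu)$ occurring in (6.8) into nonempty *clusters of level $J$*. Each cluster has $O(2^{5\delta J})$ members.

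For a cluster $\mathcal K$, let $A(\mathcal K)$ be the union of its sets $A(\mathbf t,\nu)$, and let $\mathbf t^*$ be one of its vectors. Put
$$\Phi(\Lambda)=\sum_{(\mathbf t,\nu)\in\mathcal K}\phi_{\mathbf t,\nu}(a_{\mathbf t-\mathbf t^*}\Lambda)-\Sigma_{A(\mathcal K)},\qquad G_{\mathcal K}(x)=\Phi(a_{\mathbf t^*}\Lambda_{\mathbf f(x)}).$$
Then $\|\Phi\|_{\rm Lip}\ll2^{C_3\delta J}$, with $C_3=C_3(n)$.

Let $\mathcal N'$ be the sum of the $\mathcal N'_A$ over the cluster. Since $0\le\mathcal N'\le\mathcal N_{A(\mathcal K)}$, (6.1) and (6.7) give
$$\|\mathcal N'-\Sigma_{A(\mathcal K)}\|_2^2\le\|\mathcal N_{A(\mathcal K)}-\Sigma_{A(\mathcal K)}\|_2^2+2\Sigma_{A(\mathcal K)}\|\mathcal N_{A(\mathcal K)}-\mathcal N'\|_1\ll\Sigma^*_{A(\mathcal K)}+2^{-14\delta J}.$$
By (6.7), the mean square of $\Phi(a_{\mathbf t^*}\Lambda_{\mathbf y})$ satisfies the same bound, and its mean is $O(2^{-19\delta J})$.

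Choose $\delta<1/2$ with $(2C_3+14)\delta\le c_1$. Theorem 1.3, applied to $\Phi^2$ and to $\Phi$, gives
$$\int_VG_{\mathcal K}^2\ll\Sigma^*_{A(\mathcal K)}+2^{-14\delta J},\qquad\Big|\int_V\psi\,G_{\mathcal K}\Big|\ll2^{-14\delta J}\|\psi\|_{\rm Lip}.$$

A cluster $\mathcal K'$ of level $J'$ has $\|G_{\mathcal K'}\|_{\rm Lip}\ll2^{CJ'}$. If $CJ'\le7\delta J$, the second estimate gives $|\int_VG_{\mathcal K}G_{\mathcal K'}|\ll2^{-7\delta J}$. For a given $\mathcal K$ there are $O(\log 2J)$ such $\mathcal K'$.

Each cluster belongs to only $O_\delta(1)$ of the remaining pairs, whose levels are comparable. For these we use $2|G_{\mathcal K}G_{\mathcal K'}|\le G_{\mathcal K}^2+G_{\mathcal K'}^2$. So the left side of (6.8) is
$$\ll\sum_{\mathcal K}\big(\Sigma^*_{A(\mathcal K)}+2^{-6\delta J}\big).$$
Each $\nu$ occurs in $O_\delta(1)$ clusters, and their level satisfies $j(\nu)<2J$. This proves (6.8).

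**Step 5: conclusion.** We use the quantitative Borel–Cantelli lemma [H, Lemma 1.5]. It states that if $X_\nu\ge0$, $0\le e_\nu\le e^*_\nu$, the $e_\nu$ are bounded and (6.8) holds, then almost everywhere
$$\sum_{\nu\le\nu_0}X_\nu=\sum_{\nu\le\nu_0}e_\nu+O\big(1+S^{1/2}\log^{3/2+\varepsilon}(2+S)\big),\qquad S=\sum_{\nu\le\nu_0}e_\nu^*.$$
(When $S$ is bounded, this follows from (6.8) by monotone convergence.)

Let $Q$ lie in part $\nu_0$. The series $\sum2^{-3\delta j(\nu)}$ converges, so $S\ll1+\Sigma(Q)$ by (6.2). By (6.6), the number of solutions in light boxes with $\|\mathbf q\|\le Q$ lies, up to $O_x(1)$, between $\sum_{\nu<\nu_0}X^-_\nu$ and $\sum_{\nu\le\nu_0}X^+_\nu$. Together with Step 2, this proves Theorem 1.1. ∎

**6.2.** One might expect the error term of (1.2) to hold for every monotone $\Psi$. Since $\Sigma(Q)\ll Q^n$, the following result shows that it does not.

**Proposition.** *Let $n\ge5$, and let $\mathbf f$ be any nondegenerate curve in $\mathbb R^n$. There is a monotone $\Psi<1/2$ such that, for $x$ in a set of positive measure,*
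$$|\mathcal N(\mathbf f(x),Q)-\Sigma(Q)|\gg Q^{n-2}/\log^2Q\quad\text{for infinitely many }Q.$$

*Proof.* Choose $\psi_0>0$ and a compact interval $I$ on which $|\langle f_2-f_3\rangle|\ge5\psi_0$. For $\nu\ge1$ put $\psi_\nu=\psi_0/\nu$. Let $\Psi$ vanish outside $\mathbb N^n$, and let it equal $\psi_\nu$ when $4^{\nu-1}<\sum q_i\le4^\nu$. We may lower $\Psi$ to $\psi_{\nu+1}$ on any subset of $\{\sum q_i=4^\nu\}$ without losing monotonicity.

To each integer $Q\in(\frac12 4^\nu,\frac34 4^\nu]$ assign an interval $I_Q\subset I$ of length $\asymp\psi_\nu4^{-\nu}$, so short that $\mathbf f(x)\mathbf q$ varies by at most $\psi_\nu$ on it whenever $\mathbf q\in\mathbb N^n$ and $\sum q_i=4^\nu$. The lengths tend to zero and have infinite sum. So the intervals can be arranged in infinitely many finite groups, each consisting of disjoint intervals that cover at least half of $I$.

There are $\asymp Q^{n-2}$ vectors $\mathbf q\in\mathbb N^n$ with $q_1=Q$ and $\sum q_i=4^\nu$, and all have norm $Q$. Of any two that differ by $(0,1,-1,0,\dots,0)^T$, at least one satisfies $|\langle\mathbf f(x)\mathbf q\rangle|>2\psi_0$ at the center of $I_Q$. Hence $\gg Q^{n-2}$ of these vectors fail (1.1) throughout $I_Q$.

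Lowering $\Psi$ on these vectors changes the jump of $\mathcal N-\Sigma$ at $Q$ by $\gg Q^{n-2}/\nu^2$, for every $x\in I_Q$. It affects no other jump. So, either with or without this change, the jump has absolute value $\gg Q^{n-2}/\nu^2$ on at least half of $I_Q$.

Make the appropriate choice for each $Q$. Every group then supplies a set of measure at least $|I|/4$. The upper limit of these sets also has measure at least $|I|/4$. ∎

**6.3.** The exponent $c$ produced by the proof is very small, and its best value is left open. By §6.2 it cannot exceed $2$ for curves with $n\ge5$. We also do not know whether the last sum in (1.4) is needed when $2\le n\le4$.

## References

[AG] G. Aggarwal and A. Gorodnik, *Cone upgrade for effective equidistribution and weighted Khintchine–Schmidt theorem on fractals*, arXiv:2609.04953.

[BBV] D. Badziahin, V. Beresnevich and S. Velani, *Inhomogeneous theory of dual Diophantine approximation on manifolds*, Adv. Math. 232 (2013), 1–35.

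[BHZ] T. Bénard, W. He and H. Zhang, *Khintchine dichotomy and Schmidt estimates for self-similar measures on $\mathbb R^d$*, arXiv:2508.09076.

[BCW] J. Bennett, A. Carbery and J. Wright, *A non-linear generalisation of the Loomis–Whitney inequality and applications*, Math. Res. Lett. 12 (2005).

[Be] V. Beresnevich, *A Groshev type theorem for convergence on manifolds*, Acta Math. Hungar. 94 (2002), 99–130.

[BBKM] V. Beresnevich, V. Bernik, D. Kleinbock and G. A. Margulis, *Metric Diophantine approximation: the Khintchine–Groshev theorem for nondegenerate manifolds*, Mosc. Math. J. 2 (2002), 203–225.

[BKM] V. Bernik, D. Kleinbock and G. A. Margulis, *Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions*, Int. Math. Res. Not. 2001, no. 9, 453–486.

[CY] S. Chow and L. Yang, *Effective equidistribution for multiplicative Diophantine approximation on lines*, Invent. Math. 235 (2024).

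[CYu] S. Chow and H. Yu, *Moment transference principles and multiplicative Diophantine approximation on hypersurfaces*, preprint (2024).

[Ch] M. Christ, *Convolution, curvature, and combinatorics: a case study*, Int. Math. Res. Not. 1998.

[DM] S. G. Dani and G. A. Margulis, *Limit distributions of orbits of unipotent flows and values of quadratic forms*, Adv. Soviet Math. 16 (1993).

[DJ] S. Datta and S. Jana, *Multiplicative Diophantine approximation on nondegenerate planar curves*, arXiv:2612.20652.

[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.

[H] G. Harman, *Metric Number Theory*, Oxford University Press, 1998.

[HT] R. Howe and E.-C. Tan, *Non-Abelian Harmonic Analysis*, Springer, 1992.

[Ka] N. M. Katz, *Exponential Sums and Differential Equations*, Princeton University Press, 1990.

[KM1] D. Kleinbock and G. A. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998), 339–360.

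[KM2] D. Kleinbock and G. A. Margulis, *On effective equidistribution of expanding translates of certain orbits in the space of lattices*, in Number Theory, Analysis and Geometry, Springer, 2012, 385–396.

[KT] D. Kleinbock and G. Tomanov, *Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007).

[LMW] E. Lindenstrauss, A. Mohammadi and Z. Wang, *Effective equidistribution for some one parameter unipotent flows*, arXiv:2211.11099.

[S1] W. M. Schmidt, *A metrical theorem in Diophantine approximation*, Canad. J. Math. 12 (1960), 619–631.

[S2] W. M. Schmidt, *Metrical theorems on fractional parts of sequences*, Trans. Amer. Math. Soc. 110 (1964), 493–518.

[Sh] N. A. Shah, *Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation*, Invent. Math. 177 (2009).

[SY] N. A. Shah and P. Yang, *Equidistribution of non-uniformly stretching translates of shrinking smooth curves and weighted Dirichlet approximation*, arXiv:2204.03194.

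[St] A. Strömbergsson, *An effective Ratner equidistribution result for $SL(2,\mathbb R)\ltimes\mathbb R^2$*, Duke Math. J. 164 (2015).

[Y] L. Yang, *Effective version of Ratner's equidistribution theorem for $SL(3,\mathbb R)$*, Ann. of Math. 202 (2025).
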